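# Exact Sobolev regularity for $\bar\partial$ on Lipschitz pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every relatively compact pseudoconvex domain with Lipschitz boundary in a Stein manifold, we construct one linear $\bar\partial$ solution operator that is bounded on $H^s$ for all $s\in\mathbb R$. This extends Kohn's global regularity theorem to Lipschitz boundaries and solves a problem of Shaw. The existence of one operator for all $s$ answers a question that was open even for smooth boundaries. We deduce that $\bar\partial$ has closed range on annuli with Lipschitz pseudoconvex holes. The Lipschitz hypothesis is optimal: for every weaker modulus of continuity, solvability in $H^1$ fails on some pseudoconvex domain in $\mathbb C^3$.

## 1. Introduction

### Previous results

Let $\Omega\Subset\mathbb C^n$ be pseudoconvex, and let $f$ be a $\bar\partial$-closed form with coefficients in the $L^2$ Sobolev space $H^s(\Omega)$. Does $\bar\partial u=f$ have a solution in $H^s(\Omega)$?

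Hörmander [Hö] proved this for $s=0$ with no boundary regularity. Kohn [K] proved it for $s\ge0$ when the boundary is smooth, which also leads to solvability in $C^\infty(\overline\Omega)$. Harrington [H2] treated finitely smooth boundaries and obtained $s=1$ for $C^2$ boundaries. Chakrabarti and Harrington [CH2] obtained estimates of negative order.

For general Lipschitz boundaries, the known positive range was $s<\eta/2$, where $\eta\le1$ is a Diederich–Fornæss exponent [BC, H1]. The case $s=1$ was known for special classes, such as certain products and intersections [CLS].

Kohn's operator depends on $s$, and the canonical solution is irregular on worm domains [Ba, Ch]. Operators that work for all $s\ge 0$ at once were known under extra geometric hypotheses [BS]. For all real $s$, they were constructed by Shi and Yao [SY] on smooth strictly pseudoconvex domains. Later work covered convex domains of finite type [Y1], $C^2$ strictly pseudoconvex and $C^{1,1}$ strongly $\mathbb C$-linearly convex domains [Y2], and products [YZ].

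The following problems remained open.

1. Does Kohn's theorem hold on Lipschitz pseudoconvex domains, even for $s=1$? This is Problem 3 in Shaw's 2025 paper [Sh].
2. On a smooth bounded pseudoconvex domain, is there one solution operator bounded on $H^s$ for all $s\ge0$? See [St, §5.2] and the Question in [Eh, §1].
3. Does the $L^2$ closed range and vanishing theorem for annuli hold when the pseudoconvex hole is only Lipschitz? This was conjectured by Fu, Laurent-Thiébaut and Shaw [FLS, Remark 5.10]. It was known for $C^{1,1}$ holes [CH1].

We answer all three affirmatively.

### New results

Let $X$ be a Stein manifold of dimension $n$, and let $V$ be a holomorphic vector bundle on $X$. A *form of degree $q$* is a $V$-valued $(0,q)$-form. This includes $(p,q)$-forms, by changing $V$. *Closed* means $\bar\partial$-closed.

An open set $\Omega\Subset X$ is *pseudoconvex* if it is Stein. It is *Lipschitz* if near each boundary point, in a holomorphic chart and after a real rotation, it is the region above a Lipschitz graph.

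Let $H^s_q(\Omega)$ be the space of restrictions to $\Omega$ of forms of degree $q$ in $H^s_{\rm loc}(X)$, with the quotient topology. Put $H^{-\infty}_q=\bigcup_sH^s_q$. For Lipschitz $\Omega$ and integers $k\ge0$, the space $H^k(\Omega)$ equals the space $W^k(\Omega)$ of forms with derivatives up to order $k$ in $L^2(\Omega)$, and $\bigcap_sH^s(\Omega)=C^\infty(\overline\Omega)$.

**Theorem A.** *Let $\Omega\Subset X$ be Lipschitz and pseudoconvex. There are linear operators*
$$\Pi:H^{-\infty}_q(\Omega)\to H^{-\infty}_q(\Omega)\quad(q\ge0),\qquad \mathcal H:H^{-\infty}_q(\Omega)\to H^{-\infty}_{q-1}(\Omega)\quad(q\ge1),$$
*bounded from $H^s$ to $H^s$ for every $s\in\mathbb R$, such that $\Pi$ is a projection onto the closed forms and*
$$\bar\partial\mathcal Hf=\Pi f\quad(q\ge1),\qquad \mathcal H\bar\partial f=f-\Pi f\quad(q\ge0).$$

In particular, $f=\bar\partial\mathcal Hf+\mathcal H\bar\partial f$ in positive degree, and $\mathcal H$ solves $\bar\partial$ in every $H^s(\Omega)$ and in $C^\infty(\overline\Omega)$. Applying $\Pi$ to smooth approximations shows that holomorphic sections smooth on $\overline\Omega$ are dense among those in $H^s(\Omega)$.

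The same operator turns a gain of derivatives in $L^2$ into an equal gain at every level.

**Theorem B.** *In Theorem A, let $q\ge1$ and $\varepsilon>0$. Suppose that every closed $L^2$ form of degree $q$ or $q+1$ has a solution in $H^\varepsilon(\Omega)$. Then $\mathcal H:H^s_q\to H^{s+\varepsilon}_{q-1}$ is bounded for all $s\in\mathbb R$.*

The hypothesis holds with $\varepsilon=1/2$ on piecewise smooth strictly pseudoconvex domains in $\mathbb C^n$, by Michel and Shaw [MS]. (In top degree, extend by zero and solve on a ball.) Thus, for $L^2$ Sobolev spaces, the half-derivative theorem of [SY] extends to domains with corners.

**Theorem C.** *Let $n\ge2$, and let $\Omega\Subset\Omega_1\Subset X$ be pseudoconvex, with $\Omega$ Lipschitz. On $\Omega_1\setminus\overline\Omega$, the maximal $L^2$ realization of $\bar\partial$ has closed range in every degree. Its cohomology vanishes in all degrees $q\ge1$ with $q\ne n-1$.*

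**Theorem D.** *Let $\mu$ be a concave modulus of continuity with $\mu(r)/r\to\infty$ as $r\to0$. There are a bounded pseudoconvex domain $\Omega\subset\mathbb C^3$, locally the region above a graph with modulus of continuity $O(\mu)$, and a closed $(0,1)$-form $f\in H^1(\Omega)$, such that $\bar\partial u=f$ has no solution in $W^1(\Omega)$.*

Since $H^1\subset W^1$ on every domain, Theorem D applies to either definition of the Sobolev space.

### Method

Shi and Yao [SY] construct anti-derivatives from Rychkov's reproducing formula $f=\sum_j\psi_j*\phi_j*f$ [R], whose kernels are supported in a cone. They invert derivatives one scale at a time, and the cone condition ensures that the result on $\Omega$ depends only on $f|_\Omega$.

We use this idea to invert $\bar\partial$ itself. We insert an $L^2$ solution operator $S$ between the convolutions:
$$\sum_j\psi_j*S(\phi_j*f).$$
The convolutions commute with $\bar\partial$ on $\Omega$ and absorb all derivatives, so $S$ is never differentiated.

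Patching these local operators creates errors, each containing a factor $S$. A large weight, as in Kohn's method, makes the errors small. This treats any bounded range of $s$. A Mittag-Leffler argument in operator norm then gives one operator for all $s$. Related ideas appear in Dufresnoy's use of $L^2$ estimates at successive scales [Du], and in the classical Mittag-Leffler argument for individual smooth solutions (see [St, Ch. 5]).

## 2. Preliminaries

Put $N=2n$. Fix a smooth strictly plurisubharmonic function $\varphi$ on $X$, the Kähler metric $\omega=i\partial\bar\partial\varphi$, and a Hermitian metric on $V$. For $0<h\le1$ put
$$w=e^{-\varphi/h}.$$
Norms without subscripts are $L^2$ norms. Constants $C$ are independent of $h$.

### The $L^2$ theory

We use the Hörmander–Demailly theorem [De, Ch. VIII, Theorem 6.1] in the following form. On a Stein manifold with Kähler metric $\omega$, let $E$ be a Hermitian holomorphic bundle with Nakano curvature at least $c\,\omega\otimes I$, where $c>0$. Then every closed $E$-valued $L^2$ form $f$ of type $(n,q)$, $q\ge1$, has a solution with $\|u\|^2\le c^{-1}\|f\|^2$.

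Apply this on $\Omega$ to $E=V\otimes(\Lambda^{n,0})^*$, with its metric multiplied by $w^2$. For small $h$ we may take $c=1/h$.

Let $P$ be the orthogonal projection onto the closed forms for the norm $\|wf\|$. In positive degree, let $Sf$ be the solution of $\bar\partial u=Pf$ that minimizes $\|wu\|$. In degree zero, let $S=0$. Then
$$\bar\partial P=0,\qquad \bar\partial Sg=Pg\ \ (\deg g\ge1),\qquad S\bar\partial g=g-Pg\ \ (g,\bar\partial g\in L^2),\tag{1}$$
$$\|wPg\|\le\|wg\|,\qquad \|wSg\|\le Ch^{1/2}\|wg\|.\tag{2}$$
No boundary regularity is needed here.

### Charts

Cover $\overline\Omega$ by finitely many relatively compact holomorphic charts $U_\nu$ with holomorphic frames for $V$. Choose them so that either $U_\nu\subset\Omega$, or $\Omega\cap U_\nu$ is the part of $U_\nu$ above a Lipschitz graph. There are then nonempty open convex cones $\Gamma_\nu\subset\mathbb R^N$ such that
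$$x\in\Omega\cap U_\nu,\quad y\in\Gamma_\nu,\quad x-y\in U_\nu\quad\Longrightarrow\quad x-y\in\Omega.\tag{3}$$
Choose $\chi_\nu,\theta_\nu\in C_c^\infty(U_\nu)$ with $\sum\chi_\nu=1$ near $\overline\Omega$ and $\theta_\nu=1$ near $\operatorname{supp}\chi_\nu$.

By Rychkov [R, Theorem 4.1], the region above a Lipschitz graph has an extension operator $E_\nu$ bounded on $H^s$ for all real $s$. In interior charts, let $E_\nu$ be extension by zero. Set
$$\iota f=(E_\nu(\chi_\nu f))_\nu,\qquad \pi\big((g_\nu)_\nu\big)=\sum_\nu\theta_\nu g_\nu|_\Omega.$$
For a suitable $d$ and all $s$, these are bounded maps
$$\iota:H^s_q(\Omega)\to H^s(\mathbb R^N;\mathbb C^d),\qquad \pi:H^s(\mathbb R^N;\mathbb C^d)\to H^s_q(\Omega),\qquad \pi\iota=I.\tag{4}$$
Consequently, bounds on $H^k(\Omega)$ for all integers $k$ imply bounds for all real $s$, by interpolation on $\mathbb R^N$.

### Weighted norms

On $\mathbb R^N$ put $\|g\|_{s,h}=\|(1-h^2\Delta)^{s/2}g\|$.

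For compactly supported forms on $X$ and integers $k\ge0$, put $\|F\|_{k,h}=\sum_{i\le k}h^i\|\nabla^iF\|$, using a fixed connection. Let $\|F\|_{-k,h}$ be the dual norm, tested on $C_c^\infty(X)$. The Leibniz rule and duality give two facts for each integer $k$, uniformly in $h$:

* Multiplication by a fixed smooth compactly supported form is bounded.
* For forms supported in a fixed compact subset of a chart, the norm on $X$ is equivalent to the Euclidean one.

For $k\in\mathbb Z$ define
$$|||f|||_k=\inf\{\|wF\|_{k,h}:\ F\in H^k_{\rm comp}(X),\ F|_\Omega=f\}.$$
For each fixed $h$, this is an equivalent norm on $H^k(\Omega)$.

## 3. A weighted reproducing formula in a cone

Fix an integer $M\ge1$ and a nonempty open convex cone $\Gamma$. Monomials are linearly independent on open sets, so there is a real $\eta\in C_c^\infty(\Gamma)$ with
$$\int\eta=1,\qquad \int y^\alpha\eta(y)\,dy=0\quad(0<|\alpha|<M).$$
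Put $\eta_{-1}=0$ and $\eta_j(y)=(2^j/h)^N\eta(2^jy/h)$ for $j\ge0$. Define
$$\phi_j=\eta_j-\eta_{j-1},$$
$$\psi_j=3(\eta_j+\eta_{j-1})-2(\eta_j*\eta_j+\eta_j*\eta_{j-1}+\eta_{j-1}*\eta_{j-1}).$$
The sum of $\psi_j*\phi_j$ telescopes:
$$\sum_{j=0}^J\psi_j*\phi_j=3\eta_J*\eta_J-2\eta_J*\eta_J*\eta_J.\tag{5}$$
The right side is an approximate identity as $J\to\infty$.

Both families $\kappa_j=\phi_j$ and $\kappa_j=\psi_j$ are supported in $\Gamma$ and satisfy
$$\operatorname{supp}\kappa_j\subset\{|y|\le C2^{-j}h\},\qquad \|(h\partial)^\alpha\kappa_j\|_{L^1}\le C_\alpha2^{j|\alpha|},\tag{6}$$
$$\int y^\alpha\kappa_j(y)\,dy=0\qquad(j\ge1,\ |\alpha|<M).\tag{7}$$
For (7), use $\widehat{\eta_j}(\xi)=1+O(|\xi|^M)$ and $3\cdot2-2\cdot3=0$.

**Lemma 1.** *Let $w=e^{-\varphi/h}$ with $\varphi\in C_c^\infty(\mathbb R^N;\mathbb R)$, and let $|s|<M$. Uniformly for $0<h\le1$,*
$$\sum_j4^{js}\|w(\phi_j*G)\|^2\le C\|wG\|_{s,h}^2,\tag{8}$$
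$$\Big\|w\sum_j\psi_j*G_j\Big\|_{s,h}^2\le C\sum_j4^{js}\|wG_j\|^2.\tag{9}$$
*The series in (9) converges in $H^s$ whenever the right side is finite.*

*Proof.* Let $\kappa_j$ be any real family satisfying (6) and (7), and put $A_jg=w\,\kappa_j*(w^{-1}g)$. The weight satisfies
$$C^{-1}\le \frac{w(x)}{w(x-y)}\le C\quad(|y|\le C'h),\qquad |(h\partial)^\alpha w^{\pm1}|\le C_\alpha w^{\pm1}.\tag{10}$$

For $j\ge1$, Taylor's formula and (7) give
$$\kappa_j*G(x)=\sum_{|\alpha|=M}\frac M{\alpha!}\int\!\!\int_0^1(1-t)^{M-1}\kappa_j(y)(-y)^\alpha\,\partial^\alpha G(x-ty)\,dt\,dy.$$
Take $G=w^{-1}g$. By (6), (10) and Minkowski's inequality,
$$\|A_jg\|\le C2^{-jM}\|g\|_{M,h}.\tag{11}$$
For $j=0$, this follows directly from (6) and (10).

The adjoint is $A_j^*g=w^{-1}\check\kappa_j*(wg)$, where $\check\kappa(y)=\kappa(-y)$. Letting derivatives fall on $w^{-1}$ and on the kernel gives $\|A_j^*g\|_{M,h}\le C2^{jM}\|g\|$. By duality,
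$$\|A_jg\|\le C2^{jM}\|g\|_{-M,h}.\tag{12}$$

Write $g=\sum_{l\ge0}g_l$, where $\widehat{g_l}$ is the restriction of $\hat g$ to $2^l\le(1+h^2|\xi|^2)^{1/2}<2^{l+1}$. By (11) and (12), $\|A_jg_l\|\le C2^{-M|j-l|}\|g_l\|$. Hence
$$2^{js}\|A_jg\|\le C\sum_l2^{-(M-|s|)|j-l|}\,2^{ls}\|g_l\|.$$
Young's inequality for sequences yields $\sum_j4^{js}\|A_jg\|^2\le C\|g\|_{s,h}^2$.

With $\kappa_j=\phi_j$ this is (8). The same estimate with $(\kappa_j,\varphi,s)$ replaced by $(\check\psi_j,-\varphi,-s)$ is the dual of (9). Applying (9) to tails gives convergence. ∎

### Lifting $L^2$ operators

Construct these kernels in each chart, with $\Gamma=\Gamma_\nu$. We omit $\nu$ from the notation for the kernels. Convolution acts on the coefficients of forms in the chosen coordinates and frame.

Take $h$ small, and let $\kappa$ be one of the kernels. If $x\in\Omega$ is near $\operatorname{supp}\theta_\nu$, then $x-\operatorname{supp}\kappa$ is a compact subset of $\Omega\cap U_\nu$, by (3) and (6). So for every distribution $f$ on $\Omega$, the convolution $\kappa*f$ is defined at such points, and there
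$$\bar\partial(\kappa*f)=\kappa*\bar\partial f.\tag{13}$$
It can be computed from any extension of $f$. In particular, extension by zero creates no boundary term in (13).

Let $a,a'$ be fixed smooth scalar forms of type $(0,*)$ supported in $\operatorname{supp}\theta_\nu$. Let $A$ be a bounded operator on $L^2$ forms on $\Omega$. Define
$$[a,A,a']_\nu f=\sum_{j\ge0}a\wedge\Big(\psi_j*A\big(a'\wedge(\phi_j*f)\big)\Big).$$
For $f\in H^{-\infty}(\Omega)$, the form $a'\wedge(\phi_j*f)$ lies in $C^\infty(\overline\Omega)$, so every term is defined.

**Lemma 2.** *Suppose $\|wAg\|\le c_A\|wg\|$ for all $g$. For integers $|k|<M$ and $f\in H^k(\Omega)$, the series converges in $H^k(\Omega)$, and*
$$|||\,[a,A,a']_\nu f\,|||_k\le Cc_A|||f|||_k.$$
*The constant $C$ is independent of $A$ and of small $h$. Moreover, $\sum_\nu[\chi_\nu,I,\theta_\nu]_\nu=I$.*

*Proof.* Choose $\lambda\in C_c^\infty(U_\nu)$ equal to $1$ near $\operatorname{supp}\theta_\nu$. In applying Lemma 1, replace $\varphi$ by a compactly supported function that agrees with it near $\operatorname{supp}\lambda$.

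Let $F$ extend $f$, and put $f_j=a'\wedge(\phi_j*f)$. For small $h$ we have $f_j=a'\wedge(\phi_j*(\lambda F))$ on $\Omega$. By (8),
$$\sum_j4^{jk}\|wf_j\|_{L^2(\Omega)}^2\le C\|wF\|_{k,h}^2.$$
Let $G_j$ be $\lambda Af_j$, extended by zero. Then $F'=a\wedge\sum_j\psi_j*G_j$ is a compactly supported extension of $[a,A,a']_\nu f$. By (9), the series converges in $H^k$ and
$$\|wF'\|_{k,h}\le Cc_A\|wF\|_{k,h}.$$
Taking the infimum over $F$ proves the estimate.

For small $h$, the $j$th term of $[\chi_\nu,I,\theta_\nu]_\nu f$ is $\chi_\nu(\psi_j*\phi_j*f)$, because $\theta_\nu=1$ near $\operatorname{supp}\chi_\nu$. By (5), these terms sum to $\chi_\nu f$. ∎

## 4. Proof of Theorem A

### A bounded range of indices

Call a linear operator on $H^{-m}(\Omega)$ *$m$-regular* if it is bounded from $H^k$ to $H^k$ for every integer $|k|\le m$.

**Proposition 3.** *For every $m\ge1$ there are:*

1. *an $m$-regular operator $K$ with $\bar\partial Kf=f$ for all closed $f\in H^{-m}$ of positive degree;*
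2. *in every degree, an $m$-regular projection onto the closed forms in $H^{-m}$.*

*Proof.* Take $M=m+1$ and define
$$T=\sum_\nu[\chi_\nu,S,\theta_\nu]_\nu,\qquad Q=\sum_\nu[\chi_\nu,P,\theta_\nu]_\nu,$$
$$R'=\sum_\nu[\bar\partial\chi_\nu,S,\theta_\nu]_\nu,\qquad R''=\sum_\nu[\chi_\nu,S,\bar\partial\theta_\nu]_\nu.$$
These are $m$-regular by Lemma 2. The series converge as distributions and may be differentiated term by term. By (1) and (13),
$$\bar\partial Tf=Qf+R'f\qquad(\deg f\ge1).\tag{14}$$

Let $f$ be closed, of any degree. By (13), $\bar\partial(\theta_\nu(\phi_j*f))=\bar\partial\theta_\nu\wedge(\phi_j*f)$ on $\Omega$. So (1) gives
$$S\big(\bar\partial\theta_\nu\wedge(\phi_j*f)\big)=(I-P)\big(\theta_\nu(\phi_j*f)\big).$$
Convolve with $\psi_j$, multiply by $\chi_\nu$, and sum. By the last assertion of Lemma 2,
$$Qf+R''f=f\qquad(\bar\partial f=0).\tag{15}$$
Put $R=R'-R''$. Then (14) and (15) give
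$$\bar\partial Tf=f+Rf\qquad(\bar\partial f=0,\ \deg f\ge1).\tag{16}$$
In particular, $R$ preserves closed forms of positive degree.

By (2) and Lemma 2,
$$|||Rf|||_k\le C_mh^{1/2}|||f|||_k\qquad(|k|\le m).$$
Fix $h$ so small that $C_mh^{1/2}\le1/2$. The Neumann series for $(I+R)^{-1}$ converges on each of these spaces and preserves closed forms of positive degree. By (16), $K=T(I+R)^{-1}$ proves the first assertion.

Next put $Y=Q+R''$. By (1) and (13),
$$\bar\partial Y=\sum_\nu\Big([\bar\partial\chi_\nu,P,\theta_\nu]_\nu+[\bar\partial\chi_\nu,S,\bar\partial\theta_\nu]_\nu+[\chi_\nu,P,\bar\partial\theta_\nu]_\nu\Big).$$
Thus $\bar\partial Y$ is $m$-regular, and so is $Y-K\bar\partial Y$. The latter operator takes values in closed forms, since $\bar\partial Yf$ is closed and of positive degree. It fixes every closed form, by (15). It is the required projection. ∎

### All indices at once

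Fix a degree $q$. Let $\mathcal A_m$ be the algebra of $m$-regular operators on forms of degree $q$, with norm
$$\|A\|_{\mathcal A_m}=\max_{|k|\le m}\|A\|_{H^k\to H^k}.$$
Here we use fixed unweighted Sobolev norms.

**Lemma 4.** *Every $A\in\mathcal A_{m+1}$ is a limit, in the norm of $\mathcal A_m$, of operators that are bounded on all $H^s_q(\Omega)$.*

*Proof.* Put $B=\iota A\pi$, using (4), so that $A=\pi B\iota$. For $j\ge0$ let $\Delta_j$ be the Fourier projection onto $2^j\le(1+|\xi|^2)^{1/2}<2^{j+1}$. For $j<0$ put $\Delta_j=0$. Since $B$ is bounded on $H^{\pm(m+1)}$,
$$\|\Delta_jB\Delta_l\|_{L^2\to L^2}\le C2^{-(m+1)|j-l|}.$$
For $i\in\mathbb Z$ put $B_i=\sum_l\Delta_{l+i}B\Delta_l$. By orthogonality, for every real $s$,
$$\|B_i\|_{H^s\to H^s}\le C_s2^{(|s|-m-1)|i|}.$$
So each $B_i$ is bounded on all $H^s$, and $\sum_iB_i$ converges in operator norm on $H^k$ for $|k|\le m$. The sum has the same blocks as $B$, hence equals $B$. The operators $\pi\sum_{|i|\le L}B_i\,\iota$ give the approximation. ∎

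Let $\mathcal P_m\subset\mathcal A_m$ be the set of projections onto the closed forms. It is nonempty by Proposition 3. We construct $\Pi_m\in\mathcal P_{m+1}$ with
$$\|\Pi_{m+1}-\Pi_m\|_{\mathcal A_m}\le2^{-m}.\tag{17}$$

Start with any $\Pi_1\in\mathcal P_2$. Given $\Pi_m$, choose $\Pi'\in\mathcal P_{m+2}$. On $H^{-m-1}$ we have $\Pi'\Pi_m=\Pi_m$ and $\Pi_m\Pi'=\Pi'$. Therefore
$$\Pi_m=\Pi'+\Pi'\Pi_m(I-\Pi').$$
For every $A\in\mathcal A_{m+2}$, the operator
$$\Pi_{m+1}=\Pi'+\Pi'A(I-\Pi')$$
takes values in closed forms and fixes closed forms. It thus belongs to $\mathcal P_{m+2}$. By Lemma 4 we can choose $A$ so close to $\Pi_m$ that (17) holds.

By (17), $\Pi_m$ converges in operator norm on $H^k$ for every integer $k$. The limits agree on common domains. They define a projection $\Pi$ of $H^{-\infty}_q$ onto the closed forms, bounded on every $H^k$. Do this in every degree.

For $f\in H_q^{-\infty}$ with $q\ge1$, Proposition 3 gives $u\in H_{q-1}^{-\infty}$ with $\bar\partial u=\Pi f$. Define
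$$\mathcal Hf=(I-\Pi)u.\tag{18}$$
Two choices of $u$ differ by a closed form, so $\mathcal H$ is well defined and linear. Both identities in Theorem A follow from (18).

On $H^k$ we may take $u=K\Pi f$, with $K$ from Proposition 3 and $m\ge|k|$. Hence $\mathcal H$ is bounded on every $H^k$. Interpolation gives the bounds for $\Pi$ and $\mathcal H$ for all real $s$. This proves Theorem A. ∎

## 5. Proof of Theorem B

By (18) and the hypothesis, $\mathcal H$ maps $L^2$ into $H^\varepsilon$ in degrees $q$ and $q+1$. These maps are bounded by the closed graph theorem.

The pair $(\mathcal H,\Pi)$ satisfies (1). Fix $s$, an integer $M>|s|+1$, and a small $h$. Define $T$ and $R$ as in Proposition 3, with $(\mathcal H,\Pi)$ in place of $(S,P)$. Identity (16) remains valid, because its proof did not use the smallness in (2).

Let $f\in H^s_q$. The forms $Tf$ and $Rf$ are finite sums of terms $\pm[a,\mathcal H,a']_\nu f$, in which $f_j=a'\wedge(\phi_j*f)$ has degree $q$ or $q+1$. By (8) with $\varphi=0$,
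$$\sum_j4^{js}\|f_j\|^2<\infty.$$
With $\lambda$ as in Lemma 2, choose extensions $G_j\in H^\varepsilon(\mathbb R^N)$ of $\lambda\mathcal Hf_j$ with $\|G_j\|_{H^\varepsilon}\le C\|f_j\|$. By (3), the term in question is the restriction of $a\wedge\sum_j\psi_j*G_j$.

The operator $(1-\Delta)^{\varepsilon/2}$ commutes with convolution. Applying (9), with $\varphi=0$, to $(1-\Delta)^{\varepsilon/2}G_j$ shows that this sum lies in $H^{s+\varepsilon}$. Hence $Tf,Rf\in H^{s+\varepsilon}$.

If $f$ is closed, so is $Rf$, and $u=Tf-\mathcal HRf\in H^{s+\varepsilon}$ solves $\bar\partial u=f$. For general $f$, apply this to $\Pi f$ and use (18) to get $\mathcal Hf\in H^{s+\varepsilon}$. The closed graph theorem gives boundedness. ∎

## 6. Prescribed support and annuli

Let $H^s_{\overline\Omega}$ be the space of $H^s$ forms on $X$ supported in $\overline\Omega$. Put $V'=V^*\otimes\Lambda^{n,0}$. For Lipschitz $\Omega$, the pairing $\langle g,a\rangle=\int g\wedge a$ identifies the degree $q$ part of $H^s_{\overline\Omega}$ with the dual of $H^{-s}_{n-q}(\Omega;V')$. This follows from [Mc, Theorems 3.29 and 3.30] by a partition of unity.

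**Proposition 5.** *Let $\Omega$ be as in Theorem A, let $s\in\mathbb R$, and let $g\in H^s_{\overline\Omega}$ be closed of degree $q\ge1$. If $q<n$, then $g=\bar\partial v$ for some $v\in H^s_{\overline\Omega}$. If $q=n$, this holds exactly when $g$ annihilates all sections of $V'$ that are holomorphic on $\Omega$ and smooth on $\overline\Omega$.*

*Proof.* Use Theorem A for $V'$, and define $v\in H^s_{\overline\Omega}$ by $\langle v,a\rangle=(-1)^q\langle g,\mathcal Ha\rangle$. For a test form $a$ of degree $n-q$,
$$\langle\bar\partial v,a\rangle=\langle g,\mathcal H\bar\partial a\rangle=\langle g,a\rangle-\langle g,\Pi a\rangle.$$
If $q<n$, then $\Pi a=\bar\partial\mathcal Ha$ with $\mathcal Ha\in C^\infty(\overline\Omega)$. The last term then vanishes because $g$ is closed. If $q=n$, it vanishes by the stated condition. That condition is necessary, by integration by parts. ∎

**Proof of Theorem C.** Let $G=\Omega_1\setminus\overline\Omega$, and let $f\in L^2(G)$ be closed of degree $q\ge1$. Write $f^0$ for its extension by zero to $\Omega_1$. Then $g=\bar\partial f^0$, computed in $\Omega_1$, belongs to $H^{-1}_{\overline\Omega}$. As in [CH2, Corollary 1.1], we claim that
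$$f=\bar\partial u\text{ for some }u\in L^2(G)\iff g=\bar\partial v\text{ for some }v\in H^{-1}_{\overline\Omega}.$$

Given $u$, take $v=f^0-\bar\partial u^0$.

Conversely, suppose $v$ is given. Let $\vartheta$ be the formal adjoint of $\bar\partial$, and let $\Box=\bar\partial\vartheta+\vartheta\bar\partial$. An elliptic parametrix gives $y\in H^1_{\rm loc}(X)$ with $\Box y-v$ smooth. Then $\Box\bar\partial y-g$ is smooth, so $\bar\partial y\in H^1_{\rm loc}$. Thus
$$v=\bar\partial u_1+v_1,\qquad u_1=\vartheta y\in L^2_{\rm loc}(X),\quad v_1\in L^2_{\rm loc}(X).$$
The form $f^0-v_1\in L^2(\Omega_1)$ is closed, so it equals $\bar\partial u_2$ with $u_2\in L^2(\Omega_1)$. On $G$ we have $v=0$, and therefore $f=\bar\partial(u_2-u_1)$. This proves the claim.

If $q\le n-2$, Proposition 5 supplies $v$. If $q=n$, then $g=0$. In both cases every closed $f$ is exact. If $q=n-1$, the exact forms are the closed forms with $\langle\bar\partial f^0,a\rangle=0$ for all the holomorphic sections $a$ in Proposition 5. These conditions are continuous in $f\in L^2(G)$, so the range is closed. ∎

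## 7. Proof of Theorem D

### The domain

Choose a smooth, nondecreasing, unbounded function $b:\mathbb R\to[0,\infty)$, vanishing on $(-\infty,0]$, such that
$$|b'|,\ |b''|\le\tfrac14,\qquad r\,e^{2b(\log(1/r))}\le C\mu(r)\quad(0<r\le1).\tag{19}$$
Since $\mu(r)/r\to\infty$, a sum of sufficiently sparse translates of a fixed smooth step function will do.

For $x>0$ put
$$\varrho(\xi,x)=x\exp\big(-\xi\,b(\log(1/x))-\xi^2\big).$$
Write $\xi=\log|z_1|$ and $x=-\log|z_3|$, and define
$$\Omega=\{z\in\mathbb C^3:\ |\xi|<1,\ \ 0<x<1,\ \ |z_2|<\varrho(\xi,x)\}.$$
This is a bounded connected Reinhardt domain.

For $|\xi|\le1$, the function $\Phi=-\log\varrho$ satisfies
$$\Phi_{\xi\xi}=2,\qquad \Phi_{\xi x}=-\frac{b'}x,\qquad \Phi_{xx}=\frac{1+\xi b'+\xi b''}{x^2}\ge\frac1{2x^2}.$$
So $\Phi$ is convex. Hence $\log|z_2|+\Phi$ is plurisubharmonic on the pseudoconvex set $\{|\xi|<1,\ 0<x<1\}$, and its sublevel set $\Omega$ is pseudoconvex.

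### Boundary regularity

Near a boundary point with $x>0$, the domain is defined by smooth inequalities with independent differentials. It is therefore Lipschitz there. At all other boundary points, $x=0$ and $z_2=0$.

For $|\xi|\le2$, we have $x\,\partial_x\log\varrho=1+\xi b'\in[\frac12,\frac32]$. So $\varrho(\xi,\cdot)$ extends to a homeomorphism of $[0,\infty)$. Let $\gamma(\xi,\cdot)$ be its inverse. Then
$$\partial_\xi\gamma(\xi,r)=\frac{x\,(b(\log(1/x))+2\xi)}{1+\xi b'(\log(1/x))}\bigg|_{x=\gamma(\xi,r)}\longrightarrow0\quad\text{uniformly as }r\to0.\tag{20}$$

Let $0\le x<x'\le1$, and put $d=x'-x$ and $r=\varrho(\xi,x')-\varrho(\xi,x)$. Integrating $\partial_x\varrho\ge ce^{-2b(\log(1/x))}$ over the upper half of $[x,x']$ gives
$$r\ge c\,d\,e^{-2b(\log(1/d))}.$$
If $d\ge r$, monotonicity of $b$ and (19) give $d\le C\mu(r)$. If $d\le r$, then $d\le C\mu(d)\le C\mu(r)$. Thus $\gamma$ has modulus of continuity $O(\mu)$ near $r=0$.

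Near a boundary point with $x=0$, we have $\Omega=\{\sigma<0\}$, where
$$\sigma=\max\{|\xi|-1,\ \gamma(\xi,|z_2|)-x\}.$$
Choose a constant real vector $v$ with $dz_2(v)=0$ and $dx(v)>0$ at that point. If $|\xi|=1$ there, require also $d|\xi|(v)<0$. By (20), $\sigma$ decreases along $v$ at a rate bounded below, near the point. Since $\sigma$ has modulus of continuity $O(\mu)$, the domain is locally the region above a graph over $v^\perp$ with modulus $O(\mu)$.

### Failure of the estimate

Let $\chi(\xi)$ be smooth, equal to $0$ for $\xi\le-\frac14$ and to $1$ for $\xi\ge\frac14$. For a large integer $k$, put
$$\beta=b(\log k),\qquad l=\lfloor3\beta/2\rfloor,\qquad g=z_1^lz_2z_3^k,\qquad f_k=\bar\partial(\chi g)=g\,\bar\partial\chi.$$
By (19), $|b(\log(1/x))-\beta|\le\frac14|\log(kx)|$. Substituting $t=kx$, we obtain, uniformly for $|\xi|\le1$,
$$e^{2l\xi}\int_0^1\varrho^2e^{-2kx}\,dx\asymp k^{-3}e^{\beta\xi},\tag{21}$$
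$$e^{2l\xi}\int_0^1k^2\varrho^4e^{-2kx}\,dx\asymp e^{2l\xi}\int_0^1x^{-2}\varrho^4e^{-2kx}\,dx\asymp k^{-3}e^{-\beta\xi}.\tag{22}$$
The same estimates hold with upper limit $2$.

*Upper bound for the data.* Let $\kappa$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Extend $f_k$ by
$$F_k=\kappa(x)\,\kappa(|z_2|/\varrho)\,g\,\bar\partial\chi\quad(x>0),\qquad F_k=0\quad(x\le0).$$
This form is bounded and supported where $|\xi|\le\frac14$, $0\le x\le2$ and $|z_2|\le2\varrho$. It is smooth off $\{x=0,\ z_2=0\}$, a submanifold of real codimension three, which is removable for $H^1$. Since $l\le k$ and $|\nabla\log\varrho|\le C/x$,
$$|F_k|+|\nabla F_k|\le Ce^{l\xi-kx}(1+k\varrho+\varrho/x).$$
Integrate first in $z_2$, and then use (21) and (22). This gives
$$\|f_k\|_{H^1(\Omega)}^2\le Ck^{-3}e^{\beta/4}.\tag{23}$$

*Lower bound for solutions.* Let $u\in W^1(\Omega)$ solve $\bar\partial u=f_k$. Then $u-\chi g$ is holomorphic. Average $u$ over the torus action against the character of $g$. This does not increase the $W^1$ norm. By Laurent expansion, the result is $(\chi-c_0)g$ for some constant $c_0$.

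By (21) and (22),
$$\int_{\Omega\cap\{\xi>1/2\}}|\partial_{z_2}g|^2\ge ck^{-3}e^{\beta/2},\qquad \int_{\Omega\cap\{\xi<-1/2\}}|\partial_{z_3}g|^2\ge ck^{-3}e^{\beta/2}.$$
On these two sets, $\chi-c_0$ equals $1-c_0$ and $-c_0$ respectively. Since $|1-c_0|^2+|c_0|^2\ge\frac12$,
$$\|u\|_{W^1(\Omega)}^2\ge ck^{-3}e^{\beta/2}.\tag{24}$$

Suppose that every closed $(0,1)$-form $f\in H^1(\Omega)$ had a solution in $W^1(\Omega)$. Apply the closed graph theorem to the solution map into $W^1(\Omega)/\ker\bar\partial$. It gives solutions with $\|u\|_{W^1}\le C\|f\|_{H^1}$. This contradicts (23) and (24), because $\beta\to\infty$ as $k\to\infty$. ∎
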